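\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\vr}{\varrho}
\newcommand{\tvr}{\tilde\varrho}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Compressible viscous and rotating fluids\\ with adiabatic exponent $\gamma>6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
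\maketitle

\begin{abstract}
We prove that the three-dimensional barotropic Navier--Stokes system has global finite energy weak solutions for arbitrarily large data whenever the adiabatic exponent satisfies $\gamma>6/5$. The classical theory requires $\gamma>3/2$, and $\gamma>4/3$ was reached recently on the torus. Our result covers bounded domains, the torus, and a rotating slab subject to the centrifugal force. It rests on an a priori estimate that excludes concentration of the kinetic energy, uniformly in the Mach and Rossby numbers. As a consequence, the two singular limits of Feireisl, Gallagher, G\'erard-Varet and Novotn\'y, obtained by them for $\gamma>3/2$ and $\gamma>3$, hold for every $\gamma>6/5$, and in particular for air.
\end{abstract}

\section{Introduction}

A basic model of atmospheric flow is the scaled \emph{Navier--Stokes system} for the density $\vr=\vr(t,x)$ and the velocity $\vu=\vu(t,x)$ of a rotating gas:
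\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\frac1\ep\,\vc b\times\vr\vu+\frac1{\ep^{2m}}\Grad p(\vr)
=\Div\mathbb S(\Grad\vu)+\frac1{\ep^2}\vr\Grad G,\label{i2}\\
\mathbb S(\Grad\vu)=\mu\Big(\Grad\vu+\Grad^t\vu-\frac23\Div\vu\,\mathbb I\Big)+\mu_b\,\Div\vu\,\mathbb I,\qquad \mu>0,\ \mu_b\ge0 .\label{i3}
\end{gather}
Here $\ep$ is the Rossby number, $\ep^m$ the Mach number, $\vc b$ the rotation axis and $G$ the centrifugal potential. The pressure behaves like $\vr^\gamma$ at large densities. The choice $\ep=1$, $\vc b=0$, $G=0$ gives the usual barotropic Navier--Stokes system.

Feireisl, Gallagher, G\'erard-Varet and Novotn\'y \cite{FGGN} identified the limit $\ep\to0$ in an infinite slab for ill-prepared data. They found the planar Navier--Stokes system when $m>10$ and $\gamma>3/2$, and a linear equation when $m=1$ and $\gamma>3$. Neither theorem applies to air, for which $\gamma=7/5$. The restriction $\gamma>3/2$ comes from the existence theory, where the admissible range of $\gamma$ is one of the central questions.

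In three dimensions, Lions \cite{Li} constructed global weak solutions for $\gamma\ge9/5$, and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Smaller exponents were reached under spherical symmetry by Jiang and Zhang \cite{JZ}, and in two dimensions down to $\gamma=1$ by Plotnikov and Weigant \cite{PW}. The possible concentrations for $\gamma\le3/2$ were studied by Hu \cite{Hu}. Very recently, Hong, Peng and Zhu \cite{HPZ} announced existence on tori for $\gamma>4/3$, and compactness based on fractional bounds for the momentum is the subject of a preprint by Liu and Zhang \cite{LZ}.\footnote{We have not had access to the full texts of \cite{HPZ} and \cite{LZ}. We therefore make no comparison with their methods, or with the range of exponents in \cite{LZ}, and claim no priority for the use of fractional momentum bounds as a compactness tool. Nothing below depends on these preprints.}

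We prove existence, and justify both singular limits, for all
\[
\gamma>6/5 .
\]
To our knowledge, existence for general data with $6/5<\gamma\le4/3$ is new in every three-dimensional geometry. There are two main obstacles.
\begin{itemize}
\item A lump of gas of radius $\ell$, mass $\ell$ and speed $\ell^{-1/2}$ has kinetic energy and dissipation rate of order one. Its internal energy $\ell^{3-2\gamma}$ tends to zero with $\ell$ if $\gamma<3/2$. The energy inequality therefore allows $\vr\vu\otimes\vu$ to concentrate.
\item To show that such a lump is dispersed by its own pressure, one needs test functions that are nearly convex, since the convective term is known only to be non-negative and integrable. Serre \cite{Se} obtains such functions, for inviscid gases, from the Monge--Amp\`ere equation. Their Hessians are merely measures, while the viscous stress must be paired with an $L^2$ function.
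\end{itemize}
Our starting point is Serre's idea of combining the Monge--Amp\`ere equation with the arithmetic-geometric mean inequality. We add three ingredients.
\begin{itemize}
\item \textsc{An obstacle problem.} It yields semi-convex test functions whose support has controlled volume. After a regularization due to Lasry and Lions \cite{LL}, this volume controls the $L^2$ norm of the Hessian.
\item \textsc{Time windows.} We integrate the momentum flux over short time intervals. A fast lump then appears as a thin tube, and its kinetic energy contributes to the determinant of the flux.
\item \textsc{Induction on scales.} The error made at the ends of the windows is controlled by the $H^{-1}$ norm of $\vr|\vu|$. This is the quantity being estimated, and it enters sublinearly.
\end{itemize}
Section \ref{p} contains the hypotheses and the main results. The a priori estimate is established in Section \ref{c}. Existence is proved in Section \ref{e}, and the singular limits are treated in Section \ref{s}.

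\section{Preliminaries and main results}\label{p}

\subsection{Hypotheses}

The physical space $\Omega$ is one of the following:
\begin{itemize}
\item a bounded domain of class $C^3$ in $\R^3$, with $\vu|_{\partial\Omega}=0$;
\item a flat three-dimensional torus;
\item the slab $\R^2\times(0,1)$ with complete slip. As in \cite{FGGN}, we identify it with $\R^2\times\mathcal T^1$, $\mathcal T^1=\R/2\mathbb Z$. Then $\vr$, $\vu_h=[u^1,u^2]$ and $G$ are even in $x_3$, $u^3$ is odd, and $\vc b$ is vertical.
\end{itemize}
Let $0<\ep\le1$ and $m\ge1$. The vector $\vc b$ is constant, and $G\ge0$ is smooth on $\ov\Omega$ with $|\Grad G|\le c(1+|x|)$. Both may vanish. The pressure satisfies
\begin{equation}\label{hyp}
p\in C^1[0,\infty)\cap C^2(0,\infty),\quad p(0)=0,\quad p'>0\ \text{in }(0,\infty),\quad
\lim_{\vr\to\infty}\frac{p'(\vr)}{\vr^{\gamma-1}}\in(0,\infty).
\end{equation}
The static density $\tvr_\ep\ge1$ and the relative entropy $E$ are defined by
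\[
P(\tvr_\ep)=\ep^{2(m-1)}G,\qquad P(\vr)=\int_1^\vr\frac{p'(z)}z\,{\rm d}z,\qquad
E(\vr,\tvr)=\int_{\tvr}^{\vr}\big(P(z)-P(\tvr)\big)\,{\rm d}z .
\]
The initial data $\vr_0\ge0$, $\vr_0\not\equiv0$, and $\vu_0$ are measurable and have finite energy $\mathcal E(\vr_0,\vu_0)$, where
\[
\mathcal E(\vr,\vu)=\int_\Omega\Big(\frac12\vr|\vu|^2+\frac1{\ep^{2m}}E(\vr,\tvr_\ep)\Big)\dx .
\]

\subsection{Weak solutions}\label{w}

A \emph{finite energy weak solution} is a pair $\vr\ge0$, $\vu\in L^2(0,T;W^{1,2}(\Omega;\R^3))$ that obeys the boundary conditions, satisfies \eqref{i1}, \eqref{i2} with the initial data $\vr_0$, $\vr_0\vu_0$ against test functions in $C_c^\infty([0,T)\times\Omega)$, and fulfils
\begin{equation}\label{en}
\mathcal E(\vr,\vu)(\tau)+\int_0^\tau\!\!\int_\Omega\mathbb S(\Grad\vu):\Grad\vu\dx\dt\le\mathcal E(\vr_0,\vu_0)\quad\text{for a.a. }\tau\in(0,T).
\end{equation}
Let $\mathcal B$ be the class of $b\in C^1[0,\infty)$ such that $b'$ has compact support. The solution is \emph{renormalized} if, for all $b\in\mathcal B$,
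\begin{equation}\label{ren}
\partial_tb(\vr)+\Div(b(\vr)\vu)+\big(\vr b'(\vr)-b(\vr)\big)\Div\vu=0,\qquad b(\vr)|_{t=0}=b(\vr_0).
\end{equation}

We take as known that finite energy weak solutions exist if \eqref{hyp} holds with $\gamma>3/2$. See \cite{Li,FNP,NS}, and \cite[Section 2.3]{FGGN} for the rotating slab. These solutions are renormalized. In a bounded domain, \eqref{ren} holds in the whole of $\R^3$ once $\vr$ and $\vu$ are extended by zero.

\subsection{Energy bounds}

Let $h_{\rm ess}$ be the restriction of a function $h$ to the set $\{|\vr-\tvr_\ep|\le1/2\}$, and let $h_{\rm res}=h-h_{\rm ess}$. For any $\gamma>1$, inequality \eqref{en} and Korn's inequality give (cf.\ \cite[Section 2.4]{FGGN})
\begin{gather}
\esssup_{t}\int_\Omega\vr|\vu|^2\dx+\int_0^T\|\vu\|^2_{W^{1,2}(\Omega)}\dt\le c,\label{u1}\\
\esssup_t\int_{\cO}\Big([\vr-\tvr_\ep]_{\rm ess}^2+[1+\vr^\gamma]_{\rm res}\Big)\dx\le c(\cO)\,\ep^{2m}\label{u2}
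\end{gather}
for bounded $\cO\subset\Omega$. The constants are independent of $\ep$. They depend on the data only through an upper bound for the energy and, on the torus, a lower bound for the mass.

\subsection{Main results}

\subsubsection{Global existence}

\begin{Theorem}\label{T1}
Let $p$ satisfy \eqref{hyp} with $\gamma>6/5$. For any $T>0$ and any initial data of finite energy, system \eqref{i1}--\eqref{i3} has a renormalized finite energy weak solution in $(0,T)\times\Omega$.

Moreover, every finite energy weak solution satisfies
\begin{align}
\vr|\vu|&\in L^2_{\rm loc}(0,T;H^{-s}_{\rm loc}(\Omega))&&\text{for }\ s>\frac7{5\gamma+1},\label{r1}\\
\vr|\vu|^{2+\kappa}&\in L^1_{\rm loc}((0,T)\times\Omega)&&\text{for }\ 0<\kappa<\frac{5\gamma-6}{10\gamma-5}.\label{r2}
\end{align}
These norms are bounded in terms of the constants in \eqref{u1}, \eqref{u2}, uniformly in $\ep$.
\end{Theorem}

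\begin{Remark}
An ideal gas with $d$ degrees of freedom has $\gamma=1+2/d$. The classical theory covers $d=3$, and Theorem \ref{T1} covers $d\le9$. The range $1<\gamma\le6/5$ is not settled here.
\end{Remark}

\subsubsection{Singular limits}

We write $x_h=[x_1,x_2]$, $\nabla_h^\perp=[-\partial_2,\partial_1]$, and denote the vertical mean by $\langle\cdot\rangle$.

\begin{Theorem}\label{T2}
Let $\Omega$ be the slab, $\vc b=[0,0,1]$, $G=|x_h|^2$, $\mu_b=0$, and let \eqref{hyp} hold with $\gamma>6/5$. Let $\vr_\ep,\vu_\ep$ be finite energy weak solutions with data $\tvr_\ep+\ep^mr_{0,\ep}$, $\vu_{0,\ep}$ of uniformly bounded energy. Suppose that $r_{0,\ep}$ is bounded in $L^\infty(\Omega)$ and that $r_{0,\ep}\to r_0$, $\vu_{0,\ep}\to\vc U_0$ weakly in $L^2(\Omega)$.
\begin{enumerate}
\item[(i)] If $m>10$, then $\vu_\ep\to[\vc U_h(t,x_h),0]$ weakly in $L^2(0,T;W^{1,2}(\Omega;\R^3))$, where
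\[
{\rm div}_h\vc U_h=0,\qquad\partial_t\vc U_h+{\rm div}_h(\vc U_h\otimes\vc U_h)+\nabla_h\Pi=\mu\Delta_h\vc U_h ,
\]
and $\vc U_h(0)$ is the solenoidal part of $\langle\vc U_{0,h}\rangle$.
\item[(ii)] If $m=1$, so that $\tvr_\ep=\tvr$, then along a subsequence $\vu_\ep\to[\nabla_h^\perp R,0]$ weakly in the same space, and $(\vr_\ep-\tvr)/\ep\to r=R/P'(\tvr)$ in the sense of distributions. The function $R=R(t,x_h)$ is radially symmetric, and
\begin{equation}\label{lim}
\begin{split}
\int_0^T\!\!\int_{\R^2}\big(r\,\partial_t\psi+\tvr\nabla_hR\cdot\nabla_h\partial_t\psi-\mu\Delta_hR\,\Delta_h\psi\big)\,{\rm d}x_h\dt\qquad\\
=-\int_{\R^2}\big(\langle r_0\rangle\psi(0)+\tvr\langle\vc U_{0,h}\rangle\cdot\nabla_h^\perp\psi(0)\big)\,{\rm d}x_h
\end{split}
\end{equation}
for all radially symmetric $\psi\in C_c^\infty([0,T)\times\R^2)$.
\end{enumerate}
\end{Theorem}

The limit problems and the condition $m>10$ are those of \cite{FGGN}. What is new is the range of $\gamma$.

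\section{Concentration of the kinetic energy}\label{c}

Let $\cO\subset\R^3$ be a ball and $M,\sigma\ge1$. In this section we consider distributional solutions in $(0,T)\times\cO$, with $\vr\ge0$, of
\begin{equation}\label{sys}
\partial_t\vr+\Div(\vr\vu)=0,\qquad
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad\pi=\Div\mathbb T+\vc F,
\end{equation}
such that
\begin{equation}\label{H}
\begin{gathered}
\pi\ge\frac{\sigma^2}M(\vr^\gamma-M)_+,\qquad
\esssup_t\int_\cO(\vr+\vr|\vu|^2+\pi)\dx\le M,\\
\|\mathbb T\|_{L^2((0,T)\times\cO)}+\|\vc F\|_{L^2(0,T;L^1(\cO))}\le M\sigma .
\end{gathered}
\end{equation}
The parameter $\sigma$ will be the inverse Mach number.

Fix $\chi\in C_c^\infty((0,T)\times\cO;[0,1])$. Products with $\chi$ are extended by zero to $\R\times\R^3$. Fix also a radial mollifier $\omega$ which is the square of a smooth function and is positive exactly in the open unit ball. We write $\omega_\ell=\ell^{-3}\omega(\cdot/\ell)$ and $[v]_\ell=\omega_\ell*v$, where $\ell$ ranges over the dyadic numbers $1,\frac12,\frac14,\dots$ Set
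\[
a_\ell=[\chi^2\vr]_\ell,\qquad j_\ell=[\chi^2\vr|\vu|]_\ell,\qquad e_\ell=[\chi^2\vr|\vu|^2]_\ell .
\]
Then $j_\ell^2\le a_\ell e_\ell$ and $a_\ell+e_\ell\le c\ell^{-3}$.

\begin{Proposition}\label{key}
Let $\gamma>6/5$ and assume \eqref{sys}, \eqref{H}. Then
\[
X_\ell:=\iint a_\ell\,e_\ell\dx\dt\le c\,\ell^{-\beta},\qquad\beta=\frac{14}{5\gamma+1}<2,
\]
where $c=c(\gamma,M,T,\chi)$ is independent of $\sigma$ and $\ell$.
\end{Proposition}

The proof occupies Sections \ref{tf}--\ref{is}.

\subsection{Test functions}\label{tf}

For a convex function $v$, let $\mathcal Mv(A)=|\partial v(A)|$ be its Monge--Amp\`ere measure. We use the following standard facts, see \cite{Gu,Fi}.
\begin{itemize}
\item The absolutely continuous part of $\mathcal Mv$ has density $\det D^2v$, where $D^2v$ is the a.e.\ defined Hessian. The map $v\mapsto\mathcal Mv$ is weakly continuous under locally uniform convergence.
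\item In a ball, the Dirichlet problem for $\mathcal Mv=f\dx$ with bounded $f\ge0$ and continuous boundary values is solvable, and the comparison principle holds.
\item If two convex functions satisfy $v\le w$ in a bounded open set $O$ and $v=w$ on $\partial O$, then $\partial w(O)\subset\partial v(O)$.
\end{itemize}
For obstacle problems related to the one below, see Savin \cite{Sa}.

\begin{Lemma}\label{MA}
Let $f\ge0$ be bounded with compact support in $\R^3$, let $V=\int f\dx$ and $\Lambda>1$. There is $\psi\in C_c^{1,1}(\R^3)$ such that $\mathbb H=\mathbb I+D^2\psi$ satisfies, at almost every point,
\begin{equation}\label{alt}
0\le\mathbb H\le\Lambda\mathbb I,\qquad\text{and either}\quad\det\mathbb H\ge f\quad\text{or}\quad\tr\mathbb H\ge\Lambda .
\end{equation}
Moreover, for all $j\ge0$,
\begin{equation}\label{cost}
\|D^2\psi\|_{L^2}^2\le3\Lambda V,\qquad\|\nabla\psi\|_{L^\infty}\le V^{1/3},\qquad
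\int j\,|\nabla\psi|\dx\le V^{1/2}\|j\|_{\dot H^{-1}} .
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: the obstacle problem.} Let $q(x)=|x|^2/2$, and let $\mathcal F$ be the family of convex functions $v\le q$ on $\R^3$ with $\mathcal Mv\ge f\dx$. The last condition means that $\det D^2v\ge f$ a.e.

Take $A\ge1$ and $R$ such that $f\le A^3\,1_{\{|x|<R\}}$. Consider the radial function which equals $q$ for $|x|\ge AR$ and has radial derivative $A\min(|x|,R)$ for $|x|\le AR$. It belongs to $\mathcal F$. The family $\mathcal F$ is stable under maxima and locally uniform limits. Hence $w=\sup\mathcal F$ belongs to $\mathcal F$, and $O_1=\{w<q\}$ is bounded.

Every point of $O_1$ is the centre of a ball $B$ with $\max_{\ov B}w<\min_{\ov B}q$. Replace $w$ in $B$ by the solution of $\mathcal Mv=f\dx$, $v|_{\partial B}=w$. By comparison $v\ge w$, so the resulting function is convex and belongs to $\mathcal F$. Maximality gives $v=w$. Thus $\mathcal Mw=f\dx$ in $O_1$, and
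\[
|O_1|=|\partial q(O_1)|\le|\partial w(O_1)|\le V .
\]

\emph{Step 2: regularization.} Let $g^{**}$ be the convex envelope of $g=\Lambda q-w$, and put
\[
\psi=(\Lambda-1)q-g^{**},\qquad\text{so that}\qquad\mathbb H=\Lambda\mathbb I-D^2g^{**}.
\]
Since $(\Lambda-1)q\le g^{**}\le g$, we have $w-q\le\psi\le0$. Hence $O=\{\psi<0\}\subset O_1$.

As $g$ is superlinear, each $x$ is a convex combination $\sum\lambda_ix_i$ with $g^{**}(x)=\sum\lambda_ig(x_i)$. By convexity of $w$,
\[
g^{**}(x+z)+g^{**}(x-z)-2g^{**}(x)\le\sum\lambda_i\big(g(x_i+z)+g(x_i-z)-2g(x_i)\big)\le\Lambda|z|^2 .
\]
Therefore $\psi\in C^{1,1}$ and $0\le\mathbb H\le\Lambda\mathbb I$.

At a.a.\ points where $g^{**}=g$ we have $D^2g^{**}\le D^2g$. There $\mathbb H\ge D^2w$, whence $\det\mathbb H\ge f$. A point where $g^{**}<g$ is interior to a segment on which $g^{**}$ is affine. At a.a.\ such points $\Lambda$ is an eigenvalue of $\mathbb H$. This proves \eqref{alt}.

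\emph{Step 3: estimates.} We have $D^2\psi=0$ a.e.\ outside $O$, and $\int\Delta\psi\dx=0$. Hence $\int_O\tr\mathbb H\dx=3|O|$, and
\[
\int|D^2\psi|^2\dx=\int_O\big(|\mathbb H|^2-2\tr\mathbb H+3\big)\dx\le\Lambda\int_O\tr\mathbb H\dx\le3\Lambda V .
\]
Let $d(x)={\rm dist}(x,\R^3\setminus O)$. Since $D^2\psi\ge-\mathbb I$ and both $\psi$ and $\nabla\psi$ vanish outside $O$, we have $\psi\ge-d^2/2$. The same lower bound on $D^2\psi$ gives
\[
0\ge\psi(x+\nabla\psi(x))\ge\psi(x)+\tfrac12|\nabla\psi(x)|^2 .
\]
Thus $|\nabla\psi|\le d$. It remains to observe that $d\le V^{1/3}$ and $\|\nabla d\|_{L^2}^2\le V$.
\end{proof}

\subsection{Localization and lifetime of a lump}

We multiply the momentum equation by $\chi^2$ and mollify it. This gives, in $\R\times\R^3$,
\begin{equation}\label{mom}
\partial_t[\chi^2\vr\vu]_\ell+\Div\big[\chi^2(\vr\vu\otimes\vu+\pi\mathbb I)\big]_\ell=\Div[\chi^2\mathbb T]_\ell+\vc F_\ell .
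\end{equation}
The term $\vc F_\ell$ collects $[\chi^2\vc F]_\ell$ and the terms containing derivatives of $\chi$. By \eqref{H}, $\|\vc F_\ell\|_{L^2(\R;L^1)}\le c\sigma$.

Similarly,
\[
\partial_ta_\ell=-\Div[\chi^2\vr\vu]_\ell+2[\chi\vr(\partial_t\chi+\vu\cdot\Grad\chi)]_\ell .
\]
Since $\omega_\ell+|\nabla\omega_\ell|\le c\ell^{-5/2}\sqrt{\omega_\ell}$, the Cauchy--Schwarz inequality and \eqref{H} yield $|\partial_ta_\ell|\le c\ell^{-5/2}\sqrt{a_\ell}$. Consequently there is $c_*>0$ such that
\begin{equation}\label{life}
a_\ell(t,x)\ge K\quad\Longrightarrow\quad a_\ell(t',x)\ge K/4\quad\text{for }|t'-t|\le t_K:=c_*\ell^{5/2}\sqrt K .
\end{equation}

Next, $\chi^2(\vr^\gamma-M)_+\ge((\chi^2\vr)^\gamma-M)_+$. By Jensen's inequality there are constants $K_*,c_0>0$ such that, for $K\ge K_*$,
\begin{equation}\label{pl}
[\chi^2\pi]_\ell\ge\Pi_K:=c_0\sigma^2K^\gamma\quad\text{wherever }a_\ell\ge K/4 .
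\end{equation}

\subsection{Time windows}

For $K\ge K_*$ and $h>0$ we define
\[
\mathcal A=\{(t,x):\ K\le a_\ell<2K,\ h\le e_\ell<2h\},\qquad\Theta=\Pi_K|\mathcal A|,\qquad
N_\ell=\|j_\ell\|_{L^2(\R;\dot H^{-1})} .
\]
The number $N_\ell$ is finite, because $j_\ell$ is bounded and compactly supported.

\begin{Lemma}\label{win}
We have $\ h\,t_K\,\Theta^{5/2}\le c\,\sigma^3(1+N_\ell)^2$.
\end{Lemma}

\begin{proof}
We may assume $\Theta>0$. Then $K,h\le c\ell^{-3}$ and $t_K\le c\ell$, while $\Theta\le MT$ by \eqref{pl}. The length of the windows will be
\[
\tau=\sqrt\Theta .
\]
If $\tau<t_K$, then $ht_K\Theta^{5/2}\le ht_K^6\le c$ and we are done. So let $\tau\ge t_K$.

\emph{Step 1: the averaged flux.} For $i\in\mathbb Z$, let $I_i=[i\tau,(i+1)\tau)$ and $J_i=[(i-2)\tau,(i+3)\tau]$. Let $0\le\eta_i\le1$ be supported in $J_i$ and equal to one within distance $\tau$ of $I_i$, with $|\eta_i'|\le1/\tau$. Define
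\begin{gather*}
\theta_i(x)=|\{t\in I_i:(t,x)\in\mathcal A\}|,\qquad\pi_i=\int\eta_i[\chi^2\pi]_\ell\dt,\\
\mathbb K_i=\int\eta_i[\chi^2\vr\vu\otimes\vu]_\ell\dt,\qquad\Sigma_i=\mathbb K_i+\pi_i\mathbb I .
\end{gather*}
The matrix $\mathbb K_i$ is non-negative and $\tr\mathbb K_i\ge h\theta_i$. Where $\theta_i>0$, relations \eqref{life} and \eqref{pl} give $\pi_i\ge\Pi_K\max(\theta_i,t_K)$. Hence
\begin{equation}\label{det}
\pi_i\ge\Pi_K\theta_i,\qquad\det\Sigma_i\ge\pi_i^2\tr\mathbb K_i\ge\Pi_K^2\,h\,t_K\,\theta_i^2 .
\end{equation}

\emph{Step 2: the lower bound.} For $\Lambda>1$ to be chosen, apply Lemma \ref{MA} to
\[
f_i=\frac{\Lambda^3\Pi_K}{h\,t_K}\,\theta_i ,
\]
and denote the resulting objects by $\psi_i$, $\mathbb H_i$, $V_i$. We have $\Sigma_i:\mathbb H_i\ge3(\det\Sigma_i\det\mathbb H_i)^{1/3}$ and also $\Sigma_i:\mathbb H_i\ge\pi_i\tr\mathbb H_i$. By \eqref{det}, either alternative in \eqref{alt} gives $\Sigma_i:\mathbb H_i\ge\Lambda\Pi_K\theta_i$. Since $\sum_i\int\theta_i\dx=|\mathcal A|$ and $\sum_i\int\tr\Sigma_i\dx\le c_1:=15MT$, we obtain
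\begin{equation}\label{low}
\Lambda\Theta\le c_1+\sum_i\int\Sigma_i:D^2\psi_i\dx .
\end{equation}

\emph{Step 3: the upper bound.} Testing \eqref{mom} with $\eta_i\nabla\psi_i$ gives
\[
\int\Sigma_i:D^2\psi_i\dx=\iint\Big(\eta_i[\chi^2\mathbb T]_\ell:D^2\psi_i-\eta_i\vc F_\ell\cdot\nabla\psi_i-\eta_i'[\chi^2\vr\vu]_\ell\cdot\nabla\psi_i\Big)\dx\dt .
\]
By \eqref{cost}, the right-hand side is at most
\[
c\sqrt\tau\Big((\Lambda V_i)^{1/2}\|\chi^2\mathbb T\|_{L^2(J_i;L^2)}+V_i^{1/3}\|\vc F_\ell\|_{L^2(J_i;L^1)}+\tau^{-1}V_i^{1/2}\|j_\ell\|_{L^2(J_i;\dot H^{-1})}\Big).
\]
Put
\[
W=\tau\sum_iV_i=\frac{\tau\Lambda^3\Theta}{h\,t_K}.
\]
At most $c/\tau$ of the $V_i$ are non-zero, so $\tau\sum_iV_i^{2/3}\le cW^{2/3}$. The intervals $J_i$ have bounded overlap. Summing by the Cauchy--Schwarz inequality, we deduce from \eqref{low} that
\[
\Lambda\Theta\le c_1+c\sigma(\Lambda W)^{1/2}+c\sigma W^{1/3}+c\tau^{-1}N_\ell W^{1/2}.
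\]
By Young's inequality, the third term is at most $c_1+c\sigma^{3/2}W^{1/2}$. Now choose $\Lambda=3c_1/\Theta>1$, so that $\Lambda^{1/2}=c/\tau$. We get
\[
c_1^2\le c\sigma^3(1+N_\ell)^2\,\frac W{\tau^2}\le\frac{c\,\sigma^3(1+N_\ell)^2}{h\,t_K\,\Theta^{5/2}} .\qedhere
\]
\end{proof}

\subsection{Induction on scales}\label{is}

By Lemma \ref{win} and the definitions of $t_K$ and $\Pi_K$,
\[
\iint_{\mathcal A}a_\ell e_\ell\dx\dt\le\frac{4Kh\,\Theta}{\Pi_K}
\le c\,\sigma^{-4/5}(1+N_\ell)^{4/5}\,\ell^{-1}K^{4/5-\gamma}h^{3/5}.
\]
We sum this over all dyadic $h\le c\ell^{-3}$ and over $K=2^kK_*\ell^{-\beta}$, $k\ge0$. Both series are geometric. The remaining set $\{a_\ell<K_*\ell^{-\beta}\}$ contributes at most $c\ell^{-\beta}$ to $X_\ell$. As $\sigma\ge1$ and $\beta(\gamma+1/5)=14/5$, we find
\begin{equation}\label{X}
X_\ell\le c\ell^{-\beta}+c(1+N_\ell)^{4/5}\ell^{-14/5+\beta(\gamma-4/5)}\le c(1+N_\ell)^{4/5}\ell^{-\beta}.
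\end{equation}

Next, $\widehat\omega(\xi)\ge\cos1$ for $|\xi|\le1$. Split the Fourier integral defining $N_\ell^2$ into the ball $|\xi|\le1$, the dyadic shells $1/(2r)<|\xi|\le1/r$ with $\ell\le r<1$, and the region $|\xi|>1/\ell$. Using $j_r^2\le a_re_r$, we get
\begin{equation}\label{N}
N_\ell^2\le c+c\sum_{\ell\le r\le1}r^2\iint j_r^2\dx\dt\le c+c\sum_{\ell\le r\le1}r^2X_r .
\end{equation}
The number $Y_\ell=\max_{\ell\le r\le1}r^\beta X_r$ is finite. Since $\beta<2$, \eqref{N} gives $N_r^2\le c(1+Y_\ell)$ for all $r\ge\ell$. Then \eqref{X} gives $Y_\ell\le c(1+Y_\ell)^{2/5}$, so $Y_\ell\le c$. This proves Proposition \ref{key}. \qed

\subsection{Higher integrability}

\begin{Corollary}\label{cor}
Under the hypotheses of Proposition \ref{key}, $\chi^2\vr|\vu|$ is bounded in $L^2(\R;H^{-s}(\R^3))$ for $s>\beta/2$. If in addition $\|\vu\|_{L^2(0,T;W^{1,2}(\cO))}\le M$, then $\chi^2\vr|\vu|^{2+\kappa}$ is bounded in $L^1$ for $0<\kappa<(2-\beta)/(4-\beta)$. The bounds do not depend on $\sigma$.
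\end{Corollary}

\begin{proof}
As in \eqref{N}, the square of the first norm is at most $c\sum_{r\le1}r^{2s}X_r\le c$.

For the second bound, take $1<d<3-\beta$ and put
\[
\Phi(t,x)=\sum_{r\le1\ \rm dyadic}r^{-d}\int_{|y-x|<r}\chi^2\vr\,(t,y)\,{\rm d}y .
\]
Since $\omega_r*\omega_r\ge cr^{-3}$ on the ball of radius $r$,
\[
\iint\chi^2\vr|\vu|^2\,\Phi\dx\dt\le c\sum_rr^{3-d}X_r\le c .
\]
For $L\ge1$ and a.a.\ $t$, the measure $\mathfrak m=\chi^2\vr\,1_{\{\Phi\le L\}}\dx$ gives mass at most $cLr^d$ to every ball of radius $r$. Adams' trace inequality \cite{Ad} states that such a measure satisfies
\[
\int|v|^{2d}\,{\rm d}\mathfrak m\le cL\|v\|_{W^{1,2}(\R^3)}^{2d}.
\]
We apply it to a cut-off of $\vu$. Treating separately the set $\{\Phi>L\}$, the times at which $\|\vu\|_{W^{1,2}(\cO)}>L$, and the remainder, we obtain
\[
\iint_{\{|\vu|>\lambda\}}\chi^2\vr|\vu|^2\dx\dt\le\frac cL+\frac c{L^2}+cL^{1+2d}\lambda^{2-2d}\qquad(\lambda\ge1).
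\]
For $L=\lambda^{(d-1)/(d+1)}$ the right-hand side is at most $c/L$. This proves the claim for $\kappa<(d-1)/(d+1)$, and $d$ may be taken arbitrarily close to $3-\beta$.
\end{proof}

\section{Global existence: Proof of Theorem \ref{T1}}\label{e}

\subsection{Bounds for arbitrary weak solutions}

Let $\vr,\vu$ be a finite energy weak solution and $\cO$ a small ball in $\Omega$. Choose a constant $\ov\vr$ such that $\ov\vr\ge1+\tvr_\ep$ in $\cO$ for all $\ep\le1$. With $\Pi=\ep^{-2m}(p(\vr)-p(\tvr_\ep))$, system \eqref{sys} holds for
\[
\pi=\Pi\,1_{\{\vr\ge\ov\vr\}},\qquad\mathbb T=\mathbb S(\Grad\vu)-\Pi\,1_{\{\vr<\ov\vr\}}\mathbb I,\qquad
\vc F=\frac{\vr-\tvr_\ep}{\ep^2}\Grad G-\frac1\ep\,\vc b\times\vr\vu .
\]
Since $m\ge1$, the bounds \eqref{u1}, \eqref{u2} imply \eqref{H} with $\sigma=\ep^{-m}$ and $M$ independent of $\ep$. Corollary \ref{cor} now gives \eqref{r1} and \eqref{r2}.

\subsection{Approximate solutions}

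It remains to prove existence for $6/5<\gamma\le3/2$. We may take $\ep=1$, absorbing the fixed powers of $\ep$ into $p$, $\vc b$ and $G$. We follow the scheme of \cite{Li,FNP}, with Corollary \ref{cor} taking over the role of the condition $\gamma>3/2$.

The pressure $p_n(\vr)=p(\vr)+\vr^2/n$ satisfies \eqref{hyp} with exponent $2$. Its static density $\tvr_n$ tends to $\tvr$ locally uniformly, and its relative entropy is $E(\vr,\tvr_n)+(\vr-\tvr_n)^2/n$. Let $\vr_{0,n}=\min(\vr_0,\tvr+R_n)$ for $|x|<R_n$ and $\vr_{0,n}=\tvr_n$ elsewhere, and let $\vu_{0,n}=\vu_0\,1_{\{|x|+|\vu_0|<R_n\}}$. If $R_n\to\infty$ slowly enough, the upper limit of the initial energies is at most $\mathcal E(\vr_0,\vu_0)$. Moreover, $\vr_{0,n}\to\vr_0$ and $\vr_{0,n}\vu_{0,n}\to\vr_0\vu_0$ in $L^1$ on bounded sets.

Let $\vr_n,\vu_n$ be the renormalized solutions provided by Section \ref{w}. They satisfy \eqref{u1}, and $p_n(\vr_n)$ is bounded in $L^\infty(0,T;L^1_{\rm loc})$. Corollary \ref{cor} applies with $\sigma=1$ and $\pi=p_n(\vr_n)$, so \eqref{r1} and \eqref{r2} hold uniformly in $n$. By \eqref{r2}, the $L^\gamma$ bound on $\vr_n$ and H\"older's inequality, $\vr_n|\vu_n|^2$ is bounded in $L^a_{\rm loc}((0,T)\times\Omega)$ for some $a>1$.

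Along a subsequence, $\vr_n\to\vr$ in $C_{\rm weak}([0,T];L^\gamma_{\rm loc})$ and $\vu_n\to\vu$ weakly in $L^2(0,T;W^{1,2})$. As $L^\gamma$ is locally compactly embedded in $H^{-1}$, the weak limit of $\vr_n\vu_n$ is $\vr\vu$. By \eqref{i2}, this convergence holds in $C_{\rm weak}([0,T];L_{\rm loc}^{2\gamma/(\gamma+1)})$, hence strongly in $L^2(0,T;H^{-3}_{\rm loc})$. Fix $s\in(\beta/2,1)$. Interpolation with \eqref{r1} gives
\begin{equation}\label{strong}
\vr_n\vu_n\to\vr\vu\quad\text{strongly in }L^2_{\rm loc}(0,T;H^{-s}_{\rm loc}(\Omega;\R^3)).
\end{equation}
Consequently $\vr_n\vu_n\otimes\vu_n\to\vr\vu\otimes\vu$ weakly in $L^a_{\rm loc}$. The limit also satisfies \eqref{r1}.

We may assume that $\vr_n$ generates a Young measure $Y_{t,x}$ on $[0,\infty)$. Weak limits are denoted by a bar, so that $\ov b=\int b\,{\rm d}Y$. We write $\Var b=\ov{b^2}-\ov b^{\,2}$. Finally, let $T_k(z)=\int_0^z\zeta(y/k)\,{\rm d}y$, where $\zeta$ is smooth and non-increasing, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

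\subsection{The pressure and the effective viscous flux}

Choose $q>6$ with $1-3/q>s$, and let $1/r=1/2+1/q$. Then $W^{1,r}(\R^3)\subset H^s(\R^3)$. Let $0\le\varphi\in C_c^\infty((0,T)\times\cO)$, where $\cO$ is a small ball. After a cut-off away from ${\rm supp}\,\varphi$, we regard the velocities as elements of $L^2(0,T;W^{1,2}(\R^3))$.

Suppose that $f$ is bounded, supported in ${\rm supp}\,\varphi$, and that $g=\partial_tf+\Div(f\vu)$ belongs to $L^2(0,T;L^r)$. Put
\[
\Psi=\Grad\Delta^{-1}f,\qquad
\vc Z=\partial_t\Psi+\vu\cdot\Grad\Psi=\Grad\Delta^{-1}g+\sum_j\big[u^j,\partial_j\Grad\Delta^{-1}\big]f .
\]
By the commutator theorem of Coifman and Meyer \cite{CM}, in the form used in \cite[Chapter 5]{Li}, the last sum has $W^{1,r}$ norm at most $c\|\vu\|_{W^{1,2}}\|f\|_{L^q}$. Therefore
\begin{equation}\label{Z}
\|\vc Z\|_{L^2(0,T;W^{1,r}(\cO))}\le c\big(\|g\|_{L^2(0,T;L^r)}+\|f\|_{L^\infty(0,T;L^q)}\big).
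\end{equation}

\begin{Lemma}\label{test}
Let $\vr,\vu$ satisfy \eqref{u1}, \eqref{r1} and equation \eqref{i2}, with $p(\vr)$ replaced by some $\pi\in L^1_{\rm loc}$. Then, with $\nu=\frac43\mu+\mu_b$,
\begin{equation}\label{id}
\iint\varphi\,(\nu\Div\vu-\pi)f\dx\dt=\iint\big(\varphi\,\vr\vu\cdot\vc Z+\vc W\cdot\Psi\big)\dx\dt .
\end{equation}
Here $\vc W$ is a linear combination of the components of $\vr$, $\vr\vu$, $\vr\vu\otimes\vu$, $\pi$ and $\Grad\vu$, with fixed smooth coefficients supported in ${\rm supp}\,\varphi$.
\end{Lemma}

\begin{proof}
If $f$ is smooth in $x$, we test \eqref{i2} with $\varphi\Psi$. Since $\Grad\Psi$ is symmetric with trace $f$, two integrations by parts give
\[
\int\varphi\,\mathbb S(\Grad\vu):\Grad\Psi\dx=\nu\int\varphi f\,\Div\vu\dx+2\mu\int\Psi\cdot\Big(\Div\vu\,\Grad\varphi-\sum_j\partial_j\varphi\,\Grad u^j\Big)\dx ,
\]
and \eqref{id} follows.

In general we apply this to $[f]_\ell$. By Friedrichs' commutator lemma \cite{DL}, the corresponding functions $g$ stay bounded in $L^2(0,T;L^r)$. Hence the corresponding fields $\vc Z$ converge weakly in the space appearing in \eqref{Z}. By \eqref{r1}, integration against $\varphi\vr\vu$ is a continuous functional on that space. The other terms converge by dominated convergence.
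\end{proof}

We first apply the lemma to $\vr_n,\vu_n$ with $f=\varphi(1+T_k(\vr_n))^{\gamma/q}$. By \eqref{ren}, the right-hand side of \eqref{Z} is bounded independently of $n$ and $k$, and so is $\|\Psi\|_{L^\infty}$. Letting $k\to\infty$ in \eqref{id}, we obtain
\[
\iint\varphi^2p_n(\vr_n)(1+\vr_n)^{\gamma/q}\dx\dt\le c .
\]
Thus $\vr_n^2/n\to0$ in $L^1_{\rm loc}$ and $p(\vr_n)\to\ov p$ weakly in $L^{1+1/q}_{\rm loc}$. The limit satisfies \eqref{i1}, and \eqref{i2} with the pressure $\ov p$. The initial conditions are preserved, since the convective term and the pressure are bounded in $L^\infty(0,T;L^1_{\rm loc})$.

Next let $b\in\mathcal B$. We apply the lemma to $\vr_n,\vu_n$ with $f_n=\varphi b(\vr_n)$, and to $\vr,\vu$ with $f=\varphi\ov b$. By \eqref{ren}, $f_n\to f$ in $C_{\rm weak}([0,T];L^q)$, so $\Psi_n\to\Psi$ locally uniformly. Writing
\[
\vc Z_n=\partial_t\Psi_n+\Div(\Psi_n\otimes\vu_n)-\Psi_n\Div\vu_n ,
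\]
we see that $\vc Z_n\to\vc Z$ in the sense of distributions, hence weakly in $L^2(0,T;H^s(\cO))$. Also $\vc W_n\to\vc W$ weakly in $L^1$. In view of \eqref{strong}, the right-hand sides of \eqref{id} converge. This gives Lions' identity
\begin{equation}\label{evf}
\nu\big(\ov{b\,\Div\vu}-\ov b\,\Div\vu\big)=\ov{p\,b}-\ov p\,\ov b
=\frac12\iint\big(p(z)-p(z')\big)\big(b(z)-b(z')\big)\,{\rm d}Y(z)\,{\rm d}Y(z').
\end{equation}

\subsection{Strong convergence of the density -- conclusion}

What follows is the argument of \cite{FNP}, written in terms of $Y$. Since $\vr_{0,n}\to\vr_0$ strongly, the limit of \eqref{ren} reads
\begin{equation}\label{rb}
\partial_t\ov b+\Div(\ov b\,\vu)+\ov{(\vr b'-b)\Div\vu}=0,\qquad\ov b|_{t=0}=b(\vr_0).
\end{equation}
Below, $U$ is an arbitrary bounded measurable subset of $(0,T)\times\Omega$.

\medskip\noindent\emph{Step 1: the variance is integrable.} We have $|p(z)-p(z')|\ge c(|z-z'|-1)$ with $c>0$. Hence \eqref{evf} with $b=T_k$, together with the $L^2$ bound on $\Div\vu_n$, gives
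\[
\int_U\Var T_k\le c|U|+c\Big(\int_U\Var T_k\Big)^{1/2}.
\]
Letting $k\to\infty$, we find that $\mathcal V=\iint(z-z')^2\,{\rm d}Y\,{\rm d}Y$ belongs to $L^1(U)$.

\medskip\noindent\emph{Step 2: the limit is renormalized.} Let $b\in\mathcal B$ with $b'=0$ on $[L,\infty)$. The function $\ov{T_k}$ is bounded, so its equation \eqref{rb} can be renormalized by \cite{DL}. Thus $b(\ov{T_k})$ satisfies \eqref{ren}, with $\ov{T_k}$ in place of $\vr$, up to the source term
\[
b'(\ov{T_k})\,\ov{h_k\Div\vu},\qquad 0\le h_k(z)=T_k(z)-zT_k'(z)\le z\,1_{\{z\ge k\}} .
\]
Let $k\ge4L$. On the set $\{\ov{T_k}\le L\}$ we have $Y([0,2L])\ge1/2$, and therefore
\[
\ov{h_k^2}\le8\iint_{\{z\ge k\}}(z-z')^2\,{\rm d}Y\,{\rm d}Y .
\]
By Step 1, the right-hand side tends to zero in $L^1(U)$. By the Cauchy--Schwarz inequality, so does the source term. Since $\ov{T_k}\nearrow\vr$, we obtain \eqref{ren} for $\vr,\vu$.

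\medskip\noindent\emph{Step 3: the defect vanishes.} Define $b_k\in\mathcal B$ by $b_k''(z)=\zeta(z/k)/(z+1/k)$ and $b_k=0$ on $[2k,\infty)$. Then $g_k=zb_k'-b_k$ satisfies $0\le g_k'\le1$, and $g_k'\to1$ in $(0,\infty)$. Subtract \eqref{ren} from \eqref{rb}, and use \eqref{evf} for the non-decreasing function $g_k$. For $D_k=\ov{b_k}-b_k(\vr)$ we get
\[
\partial_tD_k+\Div(D_k\vu)\le|\ov{g_k}-g_k(\vr)|\,|\Div\vu|,\qquad D_k|_{t=0}=0 .
\]
The factor $|\ov{g_k}-g_k(\vr)|$ is at most $\sqrt{\mathcal V}$ and tends to zero a.e. Moreover,
\[
0\le D_k\nearrow D=\ov{\vr\log\vr}-\vr\log\vr .
\]
We have $D\le\ov B$, where $B(z)=z\log(z/\tvr)-z+\tvr\ge0$. Since $\gamma>6/5$ and $\tvr\ge1$, we also have $B(z)^{6/5}\le cE(z,\tvr)$; this is checked separately for $z\le2\tvr$ and $z\ge2\tvr$. Hence $D\in L^\infty(0,T;L^{6/5}(\Omega))$ and $D\vu\in L^1((0,T)\times\Omega)$. Letting $k\to\infty$, we obtain
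\[
\partial_tD+\Div(D\vu)\le0,\qquad D|_{t=0}=0 .
\]
Integration in space gives $D=0$. In the slab we use a horizontal cut-off of radius $R\to\infty$, whose error is at most $cR^{-1}\|D\vu\|_{L^1}$.

By strict convexity of $z\log z$, we have $Y=\delta_\vr$ and $\ov p=p(\vr)$. Inequality \eqref{en} follows by weak lower semi-continuity. Theorem \ref{T1} is proved. \qed

\section{Singular limits: Proof of Theorem \ref{T2}}\label{s}

\subsection{The density in the convective term}

Let $\cO$ be a cylinder $\{|x_h|<R_0\}\times\mathcal T^1$. The bounds \eqref{u1}, \eqref{u2} give
\begin{equation}\label{s0}
(\vr_\ep-\tvr_\ep)\vu_\ep\to0\quad\text{in }L^2(0,T;L^1(\cO)).
\end{equation}
We claim that also
\begin{equation}\label{s1}
(\vr_\ep-\tvr_\ep)|\vu_\ep|^2\to0\quad\text{in }L^1((0,T)\times\cO).
\end{equation}
The negative part of $\vr_\ep-\tvr_\ep$ tends to zero in $L^\infty(0,T;L^{3/2}(\cO))$, and $\vu_\ep$ is bounded in $L^2(0,T;L^6)$. For the positive part,
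\[
(\vr_\ep-\tvr_\ep)_+|\vu_\ep|^2\le\lambda^2|\vr_\ep-\tvr_\ep|+\lambda^{-\kappa}\vr_\ep|\vu_\ep|^{2+\kappa}\qquad(\lambda>0).
\]
As \eqref{r2} is uniform in $\ep$, we get convergence on $(\delta,T-\delta)\times\cO$ by letting first $\ep\to0$ and then $\lambda\to\infty$. The remaining times contribute at most $c\delta$, by \eqref{u1}. This proves \eqref{s1}.

\subsection{The case $m>10$}

The analysis of the acoustic waves and of the solenoidal part in \cite[Sections 3.1--3.3]{FGGN} concerns the spatially regularized momentum. It uses only the energy bounds, which hold for any $\gamma>1$. The condition $\gamma>3/2$ enters in \cite[Section 3.4]{FGGN}, where $\vr_\ep\vu_\ep\otimes\vu_\ep$ is replaced by the tensor square of the regularized momentum. That step requires $(\vr_\ep-1)\vu_\ep\to0$ in $L^2(0,T;L^1_{\rm loc})$ and $(\vr_\ep-1)\vu_\ep\otimes\vu_\ep\to0$ in $L^1(0,T;L^1_{\rm loc})$. Since $\tvr_\ep\to1$ locally uniformly, these follow from \eqref{s0} and \eqref{s1}. This proves (i).

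\subsection{The case $m=1$}

Here \cite{FGGN} uses $\gamma>3$ to obtain compactness in space of $r_\ep=(\vr_\ep-\tvr)/\ep$. We avoid that step. The algebraic cancellation below is a version of Greenspan's observation \cite{Gr} that inertial modes do not force the geostrophic flow.

Let $\psi=\psi(x_h)$ be smooth, radially symmetric and supported in $\{|x_h|<R_0\}$, and put $\phi=[\nabla_h^\perp\psi,0]$. Then $\Div\phi=0$ and $\phi\cdot\Grad\tvr=0$. For $\lambda\in\R$, $z\in L^2(\cO;\mathbb C)$ and $\vc v\in W^{1,2}(\cO;\mathbb C^3)$, define
\begin{gather*}
L_\lambda[z,\vc v]=\Big[{\rm i}\lambda z+\Div(\tvr\vc v),\ \tvr\big({\rm i}\lambda\vc v+\vc b\times\vc v+\Grad(P'(\tvr)z)\big)\Big],\\
Q(\vc v)={\rm Re}\int_\cO\tvr\,\vc v\cdot(\vc v^*\cdot\Grad)\phi\dx ,
\end{gather*}
where the star denotes complex conjugation.

\begin{Lemma}\label{Q}
For every $\delta>0$ there is $c(\delta)$ such that, for all $\lambda$, $z$, $\vc v$,
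\[
|Q(\vc v)|\le\delta\big(\|z\|^2_{L^2(\cO)}+\|\vc v\|^2_{W^{1,2}(\cO)}\big)+\frac{c(\delta)}{1+\lambda^2}\,\|L_\lambda[z,\vc v]\|^2_{H^{-3}(\cO)} .
\]
\end{Lemma}

\begin{proof}
Otherwise there are $\lambda_n$ and normalized pairs $z_n,\vc v_n$ such that $|Q(\vc v_n)|\ge\delta$ and $L_{\lambda_n}[z_n,\vc v_n]/(1+|\lambda_n|)\to0$. By Rellich's theorem, a weak limit $z,\vc v$ has $Q(\vc v)\ne0$. If $|\lambda_n|\to\infty$, we get $\vc v=0$, which is impossible. Hence $L_\lambda[z,\vc v]=0$ for some $\lambda$, and in particular $z\in W^{1,2}$. We show that this forces $Q(\vc v)=0$.

If $\lambda=0$, then $R=P'(\tvr)z$ is independent of $x_3$ and $\vc v_h=\nabla_h^\perp R$. The vertical mean of $\Div(\tvr\vc v)=0$ gives $\vc v_h\cdot x_h=0$. The symmetric part of $\Grad\phi$ has only a radial-azimuthal component, so $Q(\vc v)=0$.

If $\lambda\ne0$, put $\vc w=\phi\cdot\Grad\vc v-\vc v\cdot\Grad\phi$. We multiply the second component of $L_\lambda[z,\vc v]=0$ by $\vc w^*$, integrate, and take the imaginary part. The first term gives $-\lambda Q(\vc v)$. The Coriolis term gives zero, because
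\[
2{\rm i}\,{\rm Im}\big((\vc b\times\vc v)\cdot\vc w^*\big)=\phi\cdot\Grad\big((\vc b\times\vc v)\cdot\vc v^*\big).
\]
Finally, $\Div(\tvr\vc w)=\phi\cdot\Grad\Div(\tvr\vc v)=-{\rm i}\lambda\,\phi\cdot\Grad z$. The pressure term therefore gives $-\frac\lambda2\int P'(\tvr)\,\phi\cdot\Grad|z|^2\dx=0$. Thus $Q(\vc v)=0$, a contradiction.
\end{proof}

By \eqref{u1}, \eqref{u2} and Taylor's formula for the pressure,
\[
\ep\partial_tr_\ep+\Div(\vr_\ep\vu_\ep)=0,\qquad
\ep\partial_t(\vr_\ep\vu_\ep)+\vc b\times\vr_\ep\vu_\ep+\tvr\Grad(P'(\tvr)r_\ep)=\ep\,\Div\mathbb F_\ep ,
\]
with $\mathbb F_\ep$ bounded in $L^2(0,T;L^1(\cO))$. The function $z_\ep=[r_\ep]_{\rm ess}$ is bounded in $L^\infty(0,T;L^2(\cO))$, and $r_\ep-z_\ep\to0$ in $L^\infty(0,T;L^1(\cO))$.

Together with \eqref{s0}, this has two consequences. First, the weak limits $r,\vc U$ of $z_\ep,\vu_\ep$ along a subsequence satisfy $L_0[r,\vc U]=0$. As in the lemma, $\vc U_h=\nabla_h^\perp R$ with $R=P'(\tvr)r$ radially symmetric. Then $\partial_3U^3=0$, and $U^3=0$ since it is odd in $x_3$.

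Second, let $\eta\in C_c^\infty(0,T)$, and let $\widehat z_\ep(\xi)$, $\widehat\vu_\ep(\xi)$ be the Fourier transforms in time of $\eta z_\ep$, $\eta\vu_\ep$. Then
\[
\int_\R\frac{\|L_{\ep\xi}[\widehat z_\ep(\xi),\widehat\vu_\ep(\xi)]\|^2_{H^{-3}(\cO)}}{1+\ep^2\xi^2}\,{\rm d}\xi\to0 .
\]
Lemma \ref{Q} and Plancherel's theorem give $\limsup_{\ep\to0}|\int\eta^2Q(\vu_\ep)\dt|\le c\delta$ for every $\delta>0$. In view of \eqref{s1} and \eqref{u1}, we conclude that
\begin{equation}\label{conv}
\int_\Omega\vr_\ep\vu_\ep\otimes\vu_\ep:\Grad\phi\dx\to0\quad\text{weakly-$(*)$ in }L^\infty(0,T).
\end{equation}

Finally, let $\psi(t,x_h)$ be the product of a function in $C_c^\infty[0,T)$ and a radially symmetric function in $C_c^\infty(\R^2)$. We test \eqref{i2} with $[\nabla_h^\perp\psi,0]$. The pressure and the centrifugal force drop out, and the convective term tends to zero by \eqref{conv}. By \eqref{i1}, the Coriolis term equals
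\[
-\frac1\ep\int_0^T\!\!\int_\Omega\vr_\ep\vu_\ep\cdot\Grad\psi\dx\dt=\int_0^T\!\!\int_\Omega r_\ep\partial_t\psi\dx\dt+\int_\Omega r_{0,\ep}\psi(0)\dx .
\]
All remaining terms converge weakly, and we obtain \eqref{lim}. General radially symmetric test functions follow by linearity and density. Theorem \ref{T2} is proved. \qed

\end{document}
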